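\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\allowdisplaybreaks[2]

\newcommand{\IE}{{\mathbb E}}
\newcommand{\IH}{{\mathbb H}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IT}{{\mathbb T}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\ip}[1]{\mathopen{\langle}#1\mathclose{\rangle}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
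\newtheorem{rem}[thm]{Remark}
\title[Amenability of singular measures]{A remark on amenability of singular quasi-invariant measures on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
C. Conley and B. Miller have left open whether the orbit equivalence relation of
$\mathrm{SL}(2,{\mathbb Z})\curvearrowright{\mathbb T}^2$ is a successor of $E_0$
under measure reducibility. We prove that it is, by showing that an ergodic non-atomic
quasi-invariant measure for this action is either amenable in the sense of Zimmer or
equivalent to the Lebesgue measure. The same holds for lattices of
$\mathrm{SL}(3,{\mathbb R})$ acting on the projective plane.
More generally, we prove that a non-atomic singular measure which is quasi-invariant
under a countable group of $C^{1+\alpha}$ diffeomorphisms of a surface carries an
equivariant field of probability measures on the tangent directions.
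\end{abstract}
\maketitle

\section{Introduction}
A countable Borel equivalence relation $E$ is called \emph{measure-hyperfinite}
if every Borel probability measure on the underlying space has a conull Borel set
on which $E$ is hyperfinite. It is \emph{measure reducible} to $F$ if every such measure
has a conull Borel set on which $E$ is Borel reducible to $F$.
C. Conley and B. Miller (\cite{cm}) have studied what lies immediately above the
hyperfinite relation $E_0$ in this order. Following them, we call $E$ a
\emph{successor of $E_0$} if it is not measure-hyperfinite and is measure reducible to
every non-measure-hyperfinite countable Borel equivalence relation which is measure
reducible to $E$. Their basic example is the orbit relation of $\SL(2,\IZ)\acts\IT^2$.
For relations of this kind they translated being a successor into uniqueness of the
non-hyperfinite ergodic quasi-invariant measure class, but their work does not decide
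whether this relation, or any other, is a successor.

Much is known about particular measures. For the Lebesgue measure on $\IT^2$,
every ergodic subrelation is hyperfinite or rigid (A. Ioana, \cite{ioana}).
For the Lebesgue measure on the projective plane, the action of a lattice of $\SL(3,\IR)$ is
strongly ergodic and gives a full factor (N. Ozawa, \cite[Theorem 11]{oz}).
The invariant and stationary measures of non-amenable subgroups of $\SL(2,\IZ)$
were classified by Bourgain--Furman--Lindenstrauss--Mozes (\cite{bflm}) and
Benoist--Quint (\cite{bq}), and Brown--Rodriguez Hertz (\cite{brh}) obtained a non-linear
version for hyperbolic measures of $C^2$ surface diffeomorphisms.
These classifications rest on a random walk which preserves the measure on average,
and they do not apply to a measure which is merely quasi-invariant.
In this note, we treat all quasi-invariant measures. We show that on any surface a
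non-atomic singular one carries an equivariant field of measures on the tangent directions
(Theorem~\ref{thm}). In the two examples above this forces amenability
(Corollary~\ref{cor}), and it follows that both orbit relations are successors of $E_0$
(Theorem~\ref{thm:succ}).

In outline, the proof resembles that of \cite[Theorem 3]{oz}. There the squared Fourier
coefficients of a central sequence are normalized pointwise, and they produce in the limit an
equivariant conditional expectation over an auxiliary $\Ga$-set. If the latter has amenable
stabilizers, the action is amenable. The central sequence corresponds here to Gaussian blurs
of the measure at finer and finer scales, and the auxiliary set to the bundle of directions.
Our sum of squares is the anisotropy of the blurs, summed over the scales.
It diverges, while the defect of equivariance stays bounded. It is moreover the Laplacian
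of an almost convex function on the hyperbolic plane of ellipses, and the place where
this function is smallest gives the field.
We borrow the calculus of the Gaussian channel from \cite{gsv,pp,eldan}, and the idea of
summing local entropies over scales from \cite{hs}.

\section{Blurred measures on the plane}
By a measure on $\IR^2$ we mean a non-zero Borel measure $\mu$ of total mass $|\mu|\le1$.
Put $\eta(t)=-t\log t$. Let $\IH$ be the set of positive definite $2\times2$ matrices of
determinant one. This is the hyperbolic plane, with $d(p,q)$ the least $r$ such that
$e^{-r}p\le q\le e^rp$. The unit speed geodesics are $\tau\mapsto M^Te^{\tau\Xi}M$, where
$M\in\SL(2,\IR)$ and $\Xi$ is a traceless symmetric matrix with $\Xi^2=1$.
The group $\GL(2,\IR)$ acts isometrically by $g\cdot p=|\det g|\,g^{-T}pg^{-1}$.
The traceless symmetric matrices form a Euclidean plane for the operator norm $|\cdot|$.

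\begin{defn}
For a positive definite matrix $Q$, put $\varphi_Q(z)=\exp(-\ip{Qz,z}/2)$ and let $Z_Q$ be
a centered Gaussian vector with covariance $Q^{-1}$. For a measure $\nu$, $p\in\IH$ and $R\geq0$,
we define the non-negative continuous functions
\[
\iota_\nu(x,Q)=-\IE\log(\varphi_Q*\nu)(x+Z_Q),\qquad
u^\nu_R(x,p)=\int_0^R\iota_\nu(x,e^\rho p)\,d\rho.
\]
For a compactly supported measure $\mu$, we put
\[
I(\mu,Q)=\int\iota_\mu(x,Q)\,d\mu(x),\qquad G_R(\mu,p)=\int_0^RI(\mu,e^\rho p)\,d\rho.
\]
Let $X$ have law $\mu/|\mu|$ and be independent of $Z_Q$, let $Y=X+Z_Q$, and let $\Sigma$ be
the conditional covariance matrix of $X$ given $Y$. Write $Q=M^TM$ and
$A=M\Sigma M^T=\lambda1+N$, with $N$ traceless. The \emph{anisotropy} of $\mu$ at $Q$ is
\[
\cE(\mu,Q)=|\mu|\,\IE|N|^2.
\]
It does not depend on the choice of $M$.
\end{defn}

\begin{rem}\label{rem:filter}
We record the standard formulas (cf.\ \cite{gsv,pp,eldan}).
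One has $|N|\le\lambda$ since $A\geq0$, and $\IE\lambda\le1$ since
$\IE\Sigma\le\IE(X-Y)(X-Y)^T=Q^{-1}$. The function $I(\mu,\,\cdot\,)$ is smooth,
by differentiation under the integral sign.

Suppose that $|\mu|=1$, and let $(Q_t)_{t\geq0}$ be a smooth path with $Q_0>0$ and $Q_t'>0$.
Let $\beta$ be a continuous centered Gaussian process with independent increments, independent of $X$,
such that $\beta_t$ has covariance $Q_t$. Put $\theta_t=Q_tX+\beta_t$ and
$Y_t=Q_t^{-1}\theta_t$, and let $(\cF_t)_t$ be the filtration of $\theta$.
Then $(X,Y_t)$ is distributed as $(X,Y)$ for $Q=Q_t$, and the law of $X$ given $\cF_t$ is
$\mu_t=\ell_t\mu$, where
\[
\ell_t(x)=\varphi_{Q_t}(Y_t-x)/(\varphi_{Q_t}*\mu)(Y_t).
\]
Let $\bar x_t$ and $\Sigma_t$ be the mean and the covariance of $\mu_t$.
The innovation $dW=d\theta-Q'\bar x\,dt$ is an $(\cF_t)$-martingale with covariance $Q'\,dt$,
and It\^o's formula gives $d\ell_t(x)=\ell_t(x)\ip{x-\bar x,dW}$. Hence $d\bar x=\Sigma\,dW$ and
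\begin{gather}
d\Sigma=-\Sigma Q'\Sigma\,dt+\int(x-\bar x)(x-\bar x)^T\ip{x-\bar x,dW}\,d\mu_t(x),\label{eq:cov}\\
d\log\ell_t(X)=\ip{X-\bar x,d\beta}+\tfrac12\ip{Q'(X-\bar x),X-\bar x}\,dt.\label{eq:ell}
\end{gather}
Since $\IE\log\ell_t(X)=I(\mu,Q_t)-1$, taking expectations yields the derivatives in $Q$:
\begin{equation}\label{eq:der}
DI[H]=\tfrac12|\mu|\,\IE\Tr(H\Sigma),\qquad D^2I[H,H]=-\tfrac12|\mu|\,\IE\Tr(H\Sigma H\Sigma).
\end{equation}
These hold for any mass, because $I(a\mu,Q)=aI(\mu,Q)+\eta(a)$ for $0<a\le1=|\mu|$.
\end{rem}

\begin{lem}\label{lem:convex}
Let $\mu$ be a compactly supported measure and $R\geq0$.
\begin{enumerate}[$(1)$]
\item The second derivative of $G_R(\mu,\,\cdot\,)$ along any unit speed geodesic is at least
$-|\mu|$, and its Laplacian satisfies
\[
\Bigl|\Delta G_R(\mu,p)-2\int_0^R\cE(\mu,e^\rho p)\,d\rho\Bigr|\le2.
\]
\item For any measure $\nu\geq\mu$ and $p,q\in\IH$, one has
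\[
\Bigl|\int\bigl(u^\nu_R(x,p)-u^\nu_R(x,q)\bigr)\,d\mu(x)-\bigl(G_R(\mu,p)-G_R(\mu,q)\bigr)\Bigr|
\le\eta(|\mu|)\,d(p,q).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Consider $I(\mu,e^\rho M^Te^{\tau\Xi}M)$ as a function of $(\rho,\tau)$.
By \eqref{eq:der}, at $\tau=0$ one has
\[
(\partial_\tau^2-\partial_\rho^2)I=\tfrac12|\mu|\,\IE\bigl(\Tr A^2-\Tr(\Xi A\Xi A)\bigr)
=2|\mu|\,\IE|N^\perp|^2,
\]
where $N^\perp$ is the component of $N$ orthogonal to $\Xi$.
Integrate over $\rho\in[0,R]$ and use $\partial_\rho I=|\mu|\,\IE\lambda\in[0,|\mu|]$.
This gives the first assertion, and adding over two orthogonal $\Xi$'s gives the second.

(2) Let $X$ have law $\nu/|\nu|$, and let $\Omega$ be an event such that
$\IP(\Omega,\,X\in\cdot\,)=\mu/|\nu|$. For $Y=X+Z_Q$ one has
$\IP(\Omega\mid Y)=(\varphi_Q*\mu)(Y)/(\varphi_Q*\nu)(Y)$, and so
\[
\delta(Q):=I(\mu,Q)-\int\iota_\nu(x,Q)\,d\mu(x)=|\nu|\,\IE\,\eta(\IP(\Omega\mid Y)).
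\]
Since $\eta$ is concave, $0\le\delta\le\eta(|\mu|)$. Moreover $\delta$ is decreasing in $Q$,
because $Y$ for a smaller $Q$ is obtained by adding independent noise.
Thus $\delta(e^\rho q)\le\delta(e^{\rho-r}p)$ for $r=d(p,q)$, and
$\int_0^R(\delta(e^\rho q)-\delta(e^\rho p))\,d\rho\le r\,\eta(|\mu|)$.
The same holds with $p$ and $q$ exchanged.
\end{proof}

For a point mass one has $A=0$, and for the Lebesgue measure one would have $A=1$.
The following says that a measure which stays isotropic for an open set of shapes
must have a part of one of these two kinds.

\begin{thm}\label{thm:energy}
Let $\mu$ be a compactly supported measure on $\IR^2$ which is non-atomic and singular with respect
to the Lebesgue measure. Then for every non-empty open subset $O\subset\IH$ one has
\[
\int_O\int_0^\infty\cE(\mu,e^\rho p)\,d\rho\,dp=\infty.
\]
\end{thm}

\begin{proof}
Suppose that the integral is finite. We may assume $|\mu|=1$. For $0<\ve\le1/4$, put
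\[
K=\begin{pmatrix}1/2&\ve-1\\ \ve+1&1/2\end{pmatrix},\qquad U=K+K^T=1+V.
\]
Then $1/2\le U\le3/2$ and $V\neq0$ is traceless.
For $M_0\in\SL(2,\IR)$, put $M_t=e^{tK}M_0$ and $Q_t=M_t^TM_t$, so that $Q_t'=M_t^TUM_t>0$.
The group $e^{t(K-1/2)}$ is conjugate to the rotation group by a matrix within $O(\ve)$ of $1$.
Hence, if $\ve$ is small, $e^{-t}Q_t\in O$ for all $t$ and all $M_0$ in some non-empty open set.
By Fubini's theorem and invariance of the Haar measure, we can choose $M_0$ such that the process
$A_t=M_t\Sigma_tM_t^T=\lambda_t1+N_t$ of Remark~\ref{rem:filter} satisfies
\begin{equation}\label{eq:N}
\IE\int_0^\infty|N_t|^2\,dt<\infty.
\end{equation}
Put $d\tilde W=M_t^{-T}dW$, which has covariance $U\,dt$. By \eqref{eq:cov},
\[
dA=b(A)\,dt+\kappa(d\tilde W),\qquad b(A)=KA+AK^T-AUA,
\]
where $\kappa(z)=\int\zeta\zeta^T\ip{\zeta,z}\,d\mu_t(x)$ with $\zeta=M_t(x-\bar x_t)$
is a symmetric $3$-tensor. Both $A$ and $\kappa$ are bounded on bounded time intervals.
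For a smooth function $F$, the drift of $F(A_t)$ is
\[
\cL F=DF[b]+\frac12\sum_{k=1}^2D^2F[\kappa_k,\kappa_k],\qquad\kappa_k=\kappa(U^{1/2}e_k).
\]
Put $s=1+\lambda$ and $w=\lambda(1-\lambda)/s$. Then $b(A)=swU+O(s|N|)$.

\begin{claim}
The process $A_t$ converges almost surely to $0$ or to $1$, and\/
$\int_0^\infty\|A_t-1\|^2\,dt<\infty$ almost surely in the second case.
\end{claim}

Write $\kappa_k=l_k1+n_k$ with $n_k$ traceless. A symmetric $3$-tensor of the form
$\delta_{ij}a_k$ is zero, and so $\sum_k|n_k|^2\geq c\|\kappa\|^2$ for some $c>0$.
Consider $h(A)=|N|^2/s$. It satisfies $Dh[b]=O(|w||N|+|N|^2)$ and
\[
D^2h[\kappa_k,\kappa_k]=\frac2s\Bigl|n_k-\frac{l_k}{s}N\Bigr|^2\geq0.
\]
Hence there are $\delta,c'>0$ such that $\sum_kD^2h[\kappa_k,\kappa_k]\geq c'\|\kappa\|^2/s$
on the region $\mathcal R=\{|N|\le\delta s\}$.
Next take a smooth function $\chi$ on the plane of traceless symmetric matrices which equals $1$ on the
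disc of radius $\delta/2$ and is supported in the disc of radius $\delta$, and put
\[
f(A)=\ip{N,V}\,\frac ws\,\chi(N/s).
\]
Then $Df=O(1)$, while $D^2f$ is $O(1/s)$ and vanishes outside $\mathcal R$. Moreover,
\[
Df[b]=|V|^2w^2+O(|w||N|+|N|^2).
\]
Indeed, where $|N|<\delta s/2$ this follows from $b=swU+O(s|N|)$ and $(w/s)'=O(1/s)$.
Elsewhere both $b$ and $w^2$ are $O(s^2)=O(|N|^2)$.
Therefore $F=f+C_1h$, with $C_1$ large enough, satisfies
\[
\cL F\geq\tfrac12|V|^2w^2+1_{\mathcal R}\|\kappa\|^2/s-C_2|N|^2.
\]
Since $F=O(\lambda)$ and $\IE\lambda_t\le1$, it follows from \eqref{eq:N} that
\begin{equation}\label{eq:fin}
\IE\int_0^\infty\bigl(w^2+|N|^2+1_{\mathcal R}\|\kappa\|^2/s\bigr)\,dt<\infty.
\end{equation}
As $|w|\geq\frac13\min\{\lambda,|1-\lambda|\}$, the distance from $A_t$ to $\{0,1\}$ is square integrable.
Now let $\psi$ be a smooth function which equals $1$ near one of the points $0$ and $1$ and is
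supported in a small neighborhood of it. Its derivatives are supported in a compact subset of
$\mathcal R\setminus\{0,1\}$, so $\IE\int_0^\infty|\cL\psi|\,dt<\infty$ by \eqref{eq:fin}.
Thus $\psi(A_t)$ converges almost surely. Since the neighborhood is arbitrarily small, Claim follows.

It remains to exclude both limits. We use the fact that a continuous local martingale
converges almost surely on the event that it is bounded on one side, and on the event that its
quadratic variation is finite.

On the event $\{A_t\to0\}$, the drift $\frac12\Tr(UA-AUA)$ of $\lambda$ is eventually at least $\lambda/4$.
So the martingale part of $\lambda$ is bounded above, hence converges, and $\int_0^\infty\lambda_t\,dt<\infty$.
Since $\IE(|M_t(X-\bar x_t)|^2\mid\cF_t)=2\lambda_t$, stopping when $\int\lambda$ reaches a given level
shows that $\int_0^\infty|M_t(X-\bar x_t)|^2\,dt<\infty$ almost surely on this event.
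By \eqref{eq:ell}, $\ell_t(X)$ then has a finite limit. On the other hand, for all $L,r>0$,
\[
\IP(\ell_t(X)\le L)=\IE\int_{\{\ell_t\le L\}}\ell_t\,d\mu
\le L\sup_y\mu(B(y,r))+\IP(|X-Y_t|\geq r).
\]
Since $\mu$ is non-atomic, $\ell_t(X)\to\infty$ in probability. Hence the event is null.

For the other event, put $v_t=M_t(\bar x_t-Y_t)$ and let
$z_t=(2\pi)^{-1}(\det Q_t)^{1/2}(\varphi_{Q_t}*\mu)(Y_t)$ be the density of the law of $Y_t$, evaluated at $Y_t$.
From $M_tY_t=M_t^{-T}\theta_t$ and It\^o's formula, one obtains
\[
dv=-K^Tv\,dt+(A-1)\,d\tilde W,\qquad d\log z=\ip{v,d\tilde W}+\tfrac12\ip{Uv,v}\,dt.
\]
The drift of $|v|^2$ is $-\ip{Uv,v}+\Tr((A-1)U(A-1))$. So on $\{A_t\to1\}$ its martingale part is bounded below,
hence converges, and $\int_0^\infty|v_t|^2\,dt<\infty$. Thus $z_t$ has a finite limit on this event.
But for every open set $O'\subset\IR^2$ with $\mu(O')=1$,
\[
\IP(z_t\le L)\le L\operatorname{Leb}(O')+\IP(Y_t\notin O'),
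\]
and the last term tends to zero. Since $\mu$ is singular, $z_t\to\infty$ in probability.
So this event is also null, in contradiction with Claim.
\end{proof}

\section{Actions on surfaces}
We first show that, up to bounded errors, the function $u^\nu_R(x,\,\cdot\,)$ obeys the maximum principle of a
convex function and depends only on the measure class, in a way which is compatible with changes of coordinates.
We write $\osc$ for the supremum minus the infimum.

\begin{lem}\label{lem:chain}
Let $\nu$ and $\nu'$ be measures on $\IR^2$, let $T\subset\IH$ be a geodesic triangle with vertices
$q_1,q_2,q_3$, and let $B\subset\IH$ be a bounded set. Then the integrals
\[
\int\Bigl(\max_{p\in T}u^\nu_R(x,p)-\max_ju^\nu_R(x,q_j)\Bigr)\,d\nu(x),\qquad
\int\osc_{p\in B}\bigl(u^\nu_R(x,p)-u^{\nu'}_R(x,p)\bigr)\,d(\nu\wedge\nu')(x)
\]
are bounded independently of $R$.
\end{lem}

\begin{proof}
Let $(f,\sigma)$ be either $(u^\nu_R,\nu)$ or $(\pm(u^\nu_R-u^{\nu'}_R),\nu\wedge\nu')$.
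By Lemma~\ref{lem:convex}, if $o$ is the midpoint of $p$ and $q$, and $\mu\le\sigma$ is compactly supported, then
\begin{equation}\label{eq:mid}
\int\bigl(2f(x,o)-f(x,p)-f(x,q)\bigr)\,d\mu(x)\le2\eta(|\mu|)\,d(p,q)+|\mu|\,d(p,q)^2.
\end{equation}
Subdivide $T$ repeatedly into four triangles by the midpoints of the sides, and let $V_n$ be the set of
vertices after $n$ steps. There are fewer than $4^n$ new vertices at step $n$, and each is the midpoint of two
points of $V_{n-1}$ at distance at most $2^{1-n}\operatorname{diam}T$.
Let $\ve_n(x)$ be the maximum of $0$ and the corresponding integrands in \eqref{eq:mid}.
Partition a bounded subset of $\{\ve_n>0\}$ according to the vertex which attains the maximum, and apply
\eqref{eq:mid} to the restrictions $\mu_i$ of $\sigma$ to the pieces. Since $\sum_i\eta(|\mu_i|)\le\log4^n$,
one gets $\int\ve_n\,d\sigma\le Cn2^{-n}$, where $C$ depends only on $T$.
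Now $\max_{V_n}f\le\max_{V_{n-1}}f+\ve_n$ and $f$ is continuous in $p$.
Hence $\int(\max_Tf-\max_jf(\,\cdot\,,q_j))\,d\sigma\le C\sum_nn2^{-n}$.
This proves the first assertion.

For $f=u^\nu_R-u^{\nu'}_R$, Lemma~\ref{lem:convex}(2), applied on the sets where the integrand has constant sign,
also gives $\int|f(x,q_i)-f(x,q_j)|\,d\sigma\le4d(q_i,q_j)$. So the second assertion holds for $B=T$.
In general, cover $B$ by a connected finite union of triangles.
\end{proof}

A diffeomorphism is of class $C^{1+\alpha}$, where $0<\alpha\le1$, if its derivative is locally $\alpha$-H\"older.

\begin{lem}\label{lem:coord}
Let $\gamma\colon O\to O'$ be a $C^{1+\alpha}$ diffeomorphism between open subsets of $\IR^2$, let $\nu$ be a measure
with $\nu(O')>0$, and put $\nu'=\gamma^{-1}_*(\nu|_{O'})$. Then for $\nu'$-a.e.\ $x$ and every bounded set $B\subset\IH$,
one has
\[
\sup_{R\geq|c|}\ \osc_{p\in B}\bigl(u^\nu_{R+c}(\gamma x,g\cdot p)-u^{\nu'}_R(x,p)\bigr)<\infty,
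\]
where $g=D_x\gamma$ and $c=-\log|\det g|$.
\end{lem}

\begin{proof}
By the Borel--Cantelli lemma applied to dyadic squares, $\nu'$-a.e.\ $x$ satisfies
$\nu'(B(x,r))\geq r^3$ for all small $r$. Fix such $x$. Put $r=e^{-\rho/2}$ and $M=r^{-1}p^{1/2}$,
and let $Z$ be a standard Gaussian vector. Then $\iota_{\nu'}(x,e^\rho p)=-\IE\log J$ and
$\iota_\nu(\gamma x,e^{\rho+c}g\cdot p)=-\IE\log J'$, where
\[
J=\int e^{-|M(x-y)+Z|^2/2}\,d\nu'(y),\qquad J'=\int e^{-|Mg^{-1}(\gamma x-y')+Z|^2/2}\,d\nu(y').
\]
Let $\rho$ be large. All the following estimates are uniform in $p\in B$.
The contribution of $B(x,r)$ and of its image shows that $J$ and $J'$ lie between
$r^3\exp(-(C+|Z|)^2)$ and $1$. So the event $|Z|>\rho$ contributes $O(e^{-\rho})$ to the expectations.
Suppose $|Z|\le\rho$. The complement of $B(x,\rho^2r)$ in $J$, and the complement of its image in $J'$,
contribute at most $\exp(-\rho^4/C)$, which is negligible against the lower bound.
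For $y\in B(x,\rho^2r)$ and $y'=\gamma y$, one has
$|Mg^{-1}(\gamma x-y')-M(x-y)|=O(\rho^4r^\alpha)$, so the two exponents differ by $O(\rho^6r^\alpha)$.
Altogether, the two values of $\iota$ differ by $O(\rho^6e^{-\alpha\rho/2})$, which is integrable in $\rho$.
\end{proof}

For a smooth second countable surface $S$, we denote by $P(TS)$ the bundle of tangent directions.
A measure on $S$ is called \emph{singular} if it is singular with respect to the Lebesgue measure class.

\begin{thm}\label{thm}
Let $\Ga$ be a countable group acting on a surface $S$ by $C^{1+\alpha}$ diffeomorphisms, and let $\nu$ be a
$\Ga$-quasi-invariant probability measure on $S$ which is non-atomic and singular.
Then there is a measurable field $m_x\in\Prob(P(T_xS))$ such that $m_{sx}=(D_xs)_*m_x$ for every $s\in\Ga$
and $\nu$-a.e.\ $x$.
\end{thm}

\begin{proof}
Take a countable atlas $(\phi_i)_i$ whose images in $\IR^2$ are pairwise disjoint, and replace $\nu$ with the
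normalization of $\sum_i2^{-i}(\phi_i)_*\nu$. The countably many local diffeomorphisms
$\gamma=\phi_js\phi_i^{-1}$ preserve the null sets, and it suffices to find a field of measures on
$P(\IR^2)$ which is equivariant under them. We write $u_R=u^\nu_R$.

View $\IH$ as the interior of the closed disc $\bar\IH$ of non-zero positive semi-definite matrices up to scalars.
The geodesics are the chords of this disc, and taking kernels identifies its boundary equivariantly with $P(\IR^2)$.
Let $\cB$ be a countable base of $\IH$ consisting of non-empty bounded open sets. Let $\mathcal K$ be the closure in
$[-\infty,\infty]^{\cB\times\cB}$ of the arrays of the form $(a(B)-a(B'))_{B,B'}$ with $a\colon\cB\to\IR$.
Each $\omega\in\mathcal K$ defines a total preorder on $\cB$, in which $B\preceq B'$ means $\omega(B,B')<+\infty$.
Put
\[
L_\omega(B)=\bigcup_{B'\preceq B}B',\qquad
D(\omega)=\bigcap_{B\in\cB}\overline{\operatorname{conv}}\,L_\omega(B)\subset\bar\IH.
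\]
The sets $L_\omega(B)$ form a chain, so $D(\omega)$ is a non-empty compact convex set.
It is a Borel function of $\omega$.

Let $\omega_R(x)\in\mathcal K$ be the array associated with $a(B)=\sup_{p\in B}u_R(x,p)$.
Along a subsequence of integers $n$, there is a measurable field $\pi_x\in\Prob(\mathcal K)$ such that
\[
\frac1n\int_n^{2n}f(\omega_R(x))\,dR\to\int f\,d\pi_x\quad\mbox{ultraweakly in $L^\infty(\nu)$}
\]
for every $f\in C(\mathcal K)$. Below, $(x,R)$ is distributed according to the product of $\nu$ and the
uniform measure on $[n,2n]$.

\begin{claim}
For a.e.\ $x$ and $\pi_x$-a.e.\ $\omega$, the set $D(\omega)$ has empty interior.
\end{claim}

If $D(\omega)$ has interior, choose a triangle $T\subset\IH$ in this interior and $B_0\in\cB$ contained in $T$.
The vertices $q_1,q_2,q_3$ of $T$ belong to the open set $\operatorname{conv}L_\omega(B_0)$.
So there are finitely many $B_i\preceq B_0$ and $p_i\in B_i$ such that the $q_j$ lie in the interior of
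$\operatorname{conv}\{p_i\}_i$. All these data can be taken from countable sets.
Thus, if Claim fails, there are fixed such data and $L>0$ for which the open condition
``$\omega(B_i,B_0)<L$ for all $i$'' has positive probability. Then $\omega_R(x)$ satisfies it with probability
bounded below for large $n$. By Lemma~\ref{lem:chain}, $\sup_{B_0}u_R-\max_ju_R(\,\cdot\,,q_j)$ is bounded above in
probability. Hence, after enlarging $L$ and passing to a subsequence, we find a vertex $q$ of $T$, numbers
$R_n\to\infty$, and subsets $X_n$ of a fixed disc in $\IR^2$ such that $\inf_n\nu(X_n)>0$ and
\[
u_{R_n}(x,p_i)-u_{R_n}(x,q)\le L\quad\mbox{for all $x\in X_n$ and all $i$}.
\]
Put $\mu_n=\nu|_{X_n}$ and $G_n=G_{R_n}(\mu_n,\,\cdot\,)-G_{R_n}(\mu_n,q)$.
By Lemma~\ref{lem:convex}, $G_n(p_i)\le L+d(p_i,q)$ and the function $G_n+\frac12d(q,\,\cdot\,)^2$ is geodesically convex.
It vanishes at $q$ and is bounded above on $\operatorname{conv}\{p_i\}_i$, so it is bounded on a disc around $q$,
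uniformly in $n$. Integrating $\Delta G_n$ against a bump function and using Lemma~\ref{lem:convex}(1) again, we obtain
a smaller disc $O$ such that
\[
\sup_n\int_O\int_0^{R_n}\cE(\mu_n,e^\rho p)\,d\rho\,dp<\infty.
\]
We may assume that $1_{X_n}\to h\neq0$ ultraweakly. The measure $\mu=h\nu$ is compactly supported, non-atomic and singular.
For each $Q$, the density of $Y$ and the conditional covariance given $Y=y$ for $\mu_n$ converge pointwise to those for $\mu$.
So Fatou's lemma gives $\int_O\int_0^\infty\cE(\mu,e^\rho p)\,d\rho\,dp<\infty$, in contradiction with
Theorem~\ref{thm:energy}. This proves Claim.

Now let $\gamma$ be one of the local diffeomorphisms, with $g=D_x\gamma$ and $c=-\log|\det g|$.
The measure $\nu'$ in Lemma~\ref{lem:coord} is equivalent to $\nu$ on the domain of $\gamma$.
So Lemmas~\ref{lem:chain} and \ref{lem:coord} show that for every bounded $B\subset\IH$,
\begin{equation}\label{eq:tight}
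\osc_{p\in B}\bigl(u_{R+c}(\gamma x,g\cdot p)-u_R(x,p)\bigr)\ \mbox{ is bounded in probability}
\end{equation}
on that domain. Along a further subsequence, the pairs $(\omega_R(x),\omega_{R+c}(\gamma x))$ converge in the above
sense to a field of measures on $\mathcal K\times\mathcal K$. Its marginals are $\pi_x$ and $\pi_{\gamma x}$,
because the shift by $c$ does not affect the averages over $[n,2n]$ in the limit.
By \eqref{eq:tight}, almost every pair $(\omega,\omega')$ has the following property for all members of $\cB$:
\[
B_1'\subset g\cdot B_1,\quad g\cdot B_2\subset B_2',\quad\omega(B_1,B_2)<+\infty
\quad\Longrightarrow\quad\omega'(B_1',B_2')<+\infty.
\]
Thus $g\cdot L_\omega(B_2)\subset L_{\omega'}(B_2')$ whenever $g\cdot B_2\subset B_2'$, and so
$g\cdot D(\omega)\subset D(\omega')$. By symmetry, equality holds.

By Claim, $D(\omega)$ is almost surely a point or a segment. If it meets the boundary circle, let $m(\omega)$ be the
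normalized counting measure on the one or two points of intersection. Otherwise, let $m(\omega)$ be the visual measure
seen from its hyperbolic midpoint. Then $m(\omega')=g_*m(\omega)$ almost surely, and
$m_x=\int m(\omega)\,d\pi_x(\omega)$ is the desired field.
\end{proof}

A non-singular action $\Ga\acts(S,\nu)$ is \emph{amenable} in the sense of Zimmer if $L^\infty(S,\nu)$ is the range of a
$\Ga$-equivariant conditional expectation on $L^\infty(\Ga\times S)$ (see \cite[Definition 1]{oz}).
The orbit relation of such an action is hyperfinite on a conull set by the Connes--Feldman--Weiss theorem (\cite{cfw}).

\begin{cor}\label{cor}
Let $\Ga$ be a countable group acting on a closed surface $S$ by $C^{1+\alpha}$ diffeomorphisms, and assume that
the action on $P(TS)$ is topologically amenable. Then $\Ga\acts(S,\nu)$ is amenable for every non-atomic singular
quasi-invariant probability measure $\nu$.
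\end{cor}

\begin{proof}
By assumption, there are continuous maps $\xi_n\colon P(TS)\to\Prob(\Ga)$ such that
$\sup_z\|s\xi_n^z-\xi_n^{sz}\|_1\to0$ for every $s\in\Ga$. With the field of Theorem~\ref{thm}, put
$h_n^t(x)=\int\xi_n^z(t)\,dm_x(z)$. Then $\sum_th_n^t=1$, and $\sum_t|h_n^{st}(sx)-h_n^t(x)|\to0$ in
$L^\infty(S,\nu)$ for every $s$. As in the proof of \cite[Theorem 3]{oz}, the conditional expectations
$\Phi_n(f)(x)=\sum_th_n^t(x)f(t,x)$ have a $\Ga$-equivariant pointwise ultraweak cluster point.
\end{proof}

In the examples we use the fact that a discrete subgroup of a Lie group $G$ acts topologically amenably on
$G/P$ for every closed cocompact amenable subgroup $P$ (\cite[Theorem 5.4.1]{bo}).

\begin{exa}\label{exa:torus}
Let $\Ga\le\GL(2,\IZ)$ be a non-amenable subgroup, acting on $S=\IT^2$. Then $P(TS)=\IT^2\times P(\IR^2)$, and
Corollary~\ref{cor} applies. For the Lebesgue measure the action is essentially free, and it is ergodic because $\Ga$
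contains a hyperbolic matrix. Hence an ergodic non-atomic quasi-invariant measure is either amenable or equivalent to the
Lebesgue measure. An action of a non-amenable group which preserves a probability measure is not amenable.
So the Lebesgue measure is not hyperfinite, and we also recover the theorem of \cite{bflm,bq} that an ergodic invariant
probability measure is either the Lebesgue measure or finitely supported.
\end{exa}

\begin{exa}\label{exa:proj}
Let $\Ga\le\SL(3,\IR)$ be a discrete subgroup, acting on $S=P(\IR^3)$. Then $P(TS)$ is the full flag manifold, and
Corollary~\ref{cor} applies. Suppose that $\Ga$ is a lattice. For the Lebesgue measure the action is essentially free,
and by \cite[Theorem 11]{oz} it is strongly ergodic, hence not hyperfinite, and $\Ga\ltimes L^\infty(S)$ is a full factor.
Our result supplies a converse: every other ergodic non-atomic quasi-invariant measure class gives an injective
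von Neumann algebra.
\end{exa}

\section{Successors of $E_0$}
We use the following facts about countable Borel equivalence relations. The hyperfinite ones are exactly those which are
Borel reducible to $E_0$ (\cite{djk}), and $E_0$ is Borel reducible to every non-smooth one (\cite{hkl}).
Deducing the theorem from uniqueness of the measure class follows \cite{cm}. We give the argument, since we do not
assume treeability.

\begin{thm}\label{thm:succ}
Let $E$ be the orbit equivalence relation of a non-amenable subgroup of $\GL(2,\IZ)$ on $S=\IT^2$, or of a lattice of
$\SL(3,\IR)$ on $S=P(\IR^3)$. Then $E$ is a successor of $E_0$.
\end{thm}

\begin{proof}
By Examples~\ref{exa:torus} and \ref{exa:proj}, the Lebesgue measure is ergodic and not hyperfinite for $E$.
Every singular Borel probability measure $\mu$ on $S$ is hyperfinite for $E$.
Indeed, enumerate the group as $(s_n)_n$ and consider the singular quasi-invariant measure $\sum_n2^{-n}(s_n)_*\mu$.
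Its atomic part lives on a countable invariant set, and Corollary~\ref{cor} applies to the rest.

Let $F$ be a countable Borel equivalence relation which is measure reducible to $E$ and is not hyperfinite for some
probability measure $\sigma$. Take a Borel reduction $\phi$ of $F$ to $E$ on a $\sigma$-conull Borel set, and let $S_0$ be
the $E$-saturation of its image. Since $\phi$ is countable-to-one, the Lusin--Novikov theorem shows that $S_0$ is Borel
and that $E|_{S_0}$ is Borel reducible to $F$. If $S_0$ were Lebesgue null, then $\phi_*\sigma$ would be singular, and
$F$ would be hyperfinite for $\sigma$. So $S_0$ is Lebesgue conull by ergodicity. In particular $E|_{S_0}$ is not smooth.

Now let $\mu$ be any Borel probability measure on $S$. Its restriction to $S\setminus S_0$ is singular, so there is a
Borel set $S_1\subset S\setminus S_0$ such that $S_0\cup S_1$ is $\mu$-conull and $E|_{S_1}$ is hyperfinite.
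The product of $E_0$ with the equality relation on the Cantor set is hyperfinite, and hence Borel reducible to
$E|_{S_0}$. The saturations of the images of its slices are uncountably many disjoint invariant Borel subsets of $S_0$.
One of them, say $S_2$, is $\mu$-null, and $E|_{S_1}$ is Borel reducible to $E|_{S_2}$.
Together with the identity map on $S_0\setminus S_2$, this reduces $E$ on the $\mu$-conull set
$(S_0\setminus S_2)\cup S_1$ to $E|_{S_0}$, and so to $F$. Thus $E$ is measure reducible to $F$.
\end{proof}

\begin{rem}
Neither assumption on $\nu$ in Theorem~\ref{thm} can be dropped, as the Lebesgue measure and the point mass at
$0\in\IT^2$ show for $\SL(2,\IZ)$. When $\nu$ is invariant, the theorem says that a non-atomic singular invariant measure
lifts to an invariant measure on $P(TS)$. In contrast with \cite{brh}, this involves no assumption on Lyapunov exponents,
integrability or compactness. We have not treated manifolds of higher dimension, where a convex set with empty interior
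in the symmetric space need not determine an amenable subgroup.
\end{rem}

\end{document}
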